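\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\df}{\mathfrak{d}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\me}{\widetilde{\alpha}}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\Fl}{\operatorname{Fl}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\KGl}{\operatorname{KGl}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Div}{\operatorname{div}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
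\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Singularities of Generalized Theta Divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the question of how singular a generalized
theta divisor can be. Let $C$ be a smooth projective complex curve and $G$
a simple, simply connected group. The Picard group of the stack $\Bun_G$
of $G$-bundles on $C$ has a positive generator $\Ll_0$. The sections of
$\Ll_0^k$ are the generalized theta functions of level $k$, and their zero
schemes are the theta divisors of level $k$. We prove bounds on the
singularities of these divisors. The bounds hold for every curve and every
nonzero theta function, and they depend only on $G$ and $k$.

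The model for such statements is the theory of a principally polarized
abelian variety $(A,\Theta)$. Koll\'ar proved that this pair is log
canonical (cf.\ \cite{Kollar}). Ein and Lazarsfeld showed that
$(A,\frac1kD)$ is log canonical for all $D\in|k\Theta|$, and that an
irreducible $\Theta$ has rational singularities (cf.\ \cite{EL}). Hacon
studied the case where $(A,\frac1kD)$ fails to be log terminal (cf.\
\cite{Hacon}). More recent work concerns multiplicities and Saito's
minimal exponent $\me$, which refines the log canonical threshold (cf.\
\cite{MP}, \cite{SY}, \cite{MengPopa}).

In the non-abelian case much is known about the spaces of theta functions,
in large part by degenerating $C$ to a nodal curve. The compactification
$\KGl_r$ of \cite{Kausz1} was designed for degenerations of this kind
(cf.\ \cite{Kausz2}). Much less is known about the individual divisors.
The results I am aware of concern the determinantal ones, such as
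$$
\Theta_\xi=\{E\mid H^0(C,E\otimes\xi)\neq0\}\subset\Bun_{\SL_r}
\qquad(\deg\xi=g-1),
$$
where $g$ is the genus of $C$. Their multiplicities are studied in
\cite{Laszlo} and \cite{CT}. Budur has determined their local structure
and minimal exponent at stable points for a general curve (cf.\
\cite{Budur}). These arguments rest on the determinantal equation, which
an arbitrary theta divisor does not come with. Nor can one expect
degeneration to help, since it gives information on singularities only for
the general curve.

Our main theorem \ref{main} says that every theta divisor $D$ of level $k$,
on every curve, has the following properties.
\begin{enumerate}
\item
The pair $(\Bun_G,\frac1kD)$ is log canonical. It is Kawamata log terminal
unless $D$ is $k$ times a divisor of level one.
\item
If $k=1$, then $D$ is normal with rational singularities. In fact
$\me(D)\geq\nu(G)$, where $\nu(G)$ is given by the table
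$$
\begin{array}{c|cccccccccc}
G&A_1,C_\ell&A_{\ell\geq2}&G_2&B_3&B_{\ell\geq4},D_{\ell\geq4}
 &F_4&E_6&E_7&E_8\\ \hline
\nu(G)&3/2&2&7/3&5/2&3&7/2&4&5&7
\end{array}
$$
Every entry of the table is optimal (cf.\ \ref{genus zero}).
\item
If $D$ has multiplicity $m$ along $Z$, then $\codim Z\geq hm/k-c(G)$. Here
$h$ is the dual Coxeter number and $c(G)$ is an explicit constant. For
$G=\SL_r$, $k=1$ and $2m-1\leq r$ one has $\codim Z\geq m^2$.
\end{enumerate}
The same holds for parabolic bundles. Statement (1) and the first half of
(2) are the non-abelian counterparts of the theorems of Koll\'ar,
Ein--Lazarsfeld and Hacon. The rest goes further. For example, the theta
divisor of level one for $E_8$ is singular only in codimension at least
$14$ in $\Bun_G$, whatever the curve. For large $m$, statement (3) improves
the bound $\codim Z\geq m/k$, which follows from (1), by the factor $h$.
The number $m^2$ is the expected codimension of Brill--Noether theory, and
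here it is obtained with no generality assumption and no determinantal
equation.

The proof has two steps. The stack of bundles with a Borel reduction at one
point carries a $\Pp^1$-fibration for each node of the affine Dynkin
diagram. A $\Q$-divisor of degree at most one on the fibres of all these
fibrations is log canonical. This step follows the argument by which Hwang
treated Grassmannians and Smirnov treated flag varieties (cf.\
\cite{Hwang1}, \cite{Hwang2}, \cite{Smirnov}), and it goes back to the
product theorem of Esnault and Viehweg (cf.\ \cite{EV}).

A theta function has nonzero degree on just one of these fibrations. In the
second step we make use of the others. From the derivatives of the theta
function we form determinants which have their degrees at the remaining
nodes and which vanish where $D$ is singular. They are of the kind familiar
from Hirota's treatment of the Toda lattice (cf.\ \cite{Hirota}). That they
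are not identically zero follows from a form of the Ward identity of
\cite{TUY}. An inequality of Cluckers, Koll\'ar and Musta\c{t}\u{a} (cf.\
\cite{CKM}) then leads to the minimal exponent. As far as I know, this use
of the determinants is new.

The fibrations are set up in section \ref{construction}, and the main
theorem is formulated in section \ref{theta}. We construct the determinants
in section \ref{exterior} and finish the proof in section \ref{proof}.
Section \ref{sharp} shows that the bounds are attained. In section
\ref{nodal} we pass to nodal curves and to the boundary of $\KGl_r$.

\section{An elementary example}

The following informal discussion of the simplest case is not used later.
Let $G=\SL_2$ and let $\tau$ be a theta function of level one. Fix a point
$x\in C$ and consider pairs consisting of a bundle $E$ and a line in its
fibre at $x$. Two rational curves pass through such a pair. On the first,
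which we call of type $1$, the bundle stays fixed and the line moves. On
the second, of type $0$, the subsheaf $E'\subset E$ of colength one defined
by the line stays fixed and $E\supset E'$ moves. The degrees of $\tau$ on
the curves of type $0$ and $1$ are $(1,0)$.

Now modify $E$ along curves of type $0$ at two points $x$ and $y$, with
parameters $s$ and $s'$. Then $\tau=a+bs+cs'+dss'$, and
$$
\Delta:=\tau\,\partial_s\partial_{s'}\tau-\partial_s\tau\,\partial_{s'}\tau
=ad-bc
$$
does not depend on $s$. Globally $\Delta$ is a section of a line bundle
whose degrees at $x$ are $(0,2)$. If $\Delta\neq0$, then the $\Q$-divisor
$\Div\tau+\frac12\Div\Delta$ has degrees $(1,1)$, so by the first step it
is log canonical.

Both $\tau$ and $\Delta$ lie in the ideal $(\tau)+J_\tau^2$, where $J_\tau$
is the Jacobian ideal. Hence the log canonical threshold of this ideal is
at least $1+\frac12$. This is the value for the quadric cone
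$u_1u_3-u_2^2$. In the sense of this invariant, no theta divisor of level
one is worse than the quadric cone.

\section{Notations}
\label{notation}

We work over $\C$ and use the following conventions.

\begin{itemize}
\item
All ambient stacks are smooth and locally of finite type. Multiplier
ideals, log canonical thresholds, minimal exponents, multiplicities and
codimensions are computed on smooth charts. They are compatible with smooth
pull-back. A lower bound for one of them is meant to hold at every point.
\item
We write $A(v)$ for the log discrepancy of a divisorial valuation $v$. An
effective $\Q$-divisor $\Gamma$ is log canonical (lc) if
$A(v)\geq v(\Gamma)$ for all $v$. It is Kawamata log terminal (klt) if the
inequality is always strict. The non-klt locus of $\Gamma$ is the zero set
of the multiplier ideal $\J(\Gamma)$. For an ideal $\af$ we have
$\lct(\af)=\inf_vA(v)/v(\af)$. See \cite[Chapter 9]{Laz}.
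\item
For a section $\tau$ of a line bundle, $\df_b$ is the ideal generated by
the derivatives of order at most $b$ of a local equation of $\tau$. These
ideals commute with smooth pull-back, and any derivation maps $\df_b$ into
$\df_{b+1}$. Note that $\df_0+\df_1^2=(\tau)+J_\tau^2$.
\item
$G$ is simple and simply connected of rank $\ell$, with Lie algebra $\g$,
Borel subgroup $B$ and fundamental weights $\omega_i$. The invariant form
is normalized so that long roots have square length $2$.
\item
$I=\{0,\dots,\ell\}$ is the set of nodes of the affine Dynkin diagram. A
\emph{weight} is an element of the $\Q$-vector space with basis $\Lambda_i$
$(i\in I)$. Weights are compared coefficientwise. We put
$\rho=\sum_i\Lambda_i$, and we identify the simple root $\alpha_j$ with
$\sum_i\langle\alpha_j,\alpha_i^\vee\rangle\Lambda_i$.
\item
The $a_i^\vee$ are the dual Kac labels, so that $a_0^\vee=1$,
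$h=\sum_ia_i^\vee$ and $\sum_ia_i^\vee\langle\alpha_j,\alpha_i^\vee\rangle=0$
for all $j$.
\end{itemize}

We also need three results on a hypersurface $f=0$ in a smooth variety.
Its minimal exponent $\me(f)$ is the negative of the largest root of
$b_f(s)/(s+1)$, where $b_f$ is the Bernstein--Sato polynomial.
\begin{enumerate}
\item[(S1)]
One has $\me(f)\geq\lct((f)+J_f^2)$ (cf.\ \cite[Theorem 1.2]{CKM}). The
hypersurface has rational singularities if and only if $\me(f)>1$ (cf.\
\cite[Theorem 0.4]{Saito}).
\item[(S2)]
Give positive weights $w_i$ to local coordinates at a singular point of the
hypersurface. If $f$ has weighted order $w$, then $\me(f)\leq\sum_iw_i/w$
(cf.\ \cite[Proposition 2.1]{CDM}).
\item[(S3)]
Suppose that $\frac1k\Div f$ is not klt at a point where $f$ has
multiplicity at most $k$. Then $\Div f$ has a component of multiplicity $k$
through this point (cf.\ \cite[9.5.13]{Laz} and \cite{GZ}).
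\end{enumerate}

\section{Construction of the Hecke fibrations}
\label{construction}

Let $C$ be a smooth connected projective curve of any genus $g$. Let
$\Sigma\subset C$ be a finite subscheme and put $H:=G(\Oo_\Sigma)$. This
group acts on the stack $\Bun_G^\Sigma$ of $G$-bundles trivialized along
$\Sigma$. For a smooth connected $H$-variety $Y$ we define
$$
\X=\X(Y):=[(\Bun_G^\Sigma\times Y)/H].
$$
Each $H$-orbit in $Y$ gives a locally closed substack of $\X$, which we
call a \emph{stratum}. Parabolic structures and level structures correspond
to homogeneous $Y$, and then there is only one stratum.

Fix a point $x\in C\setminus\Sigma$ with a local parameter $t$. For a proper
subset $J\subset I$ let $P_J\subset G(\C((t)))$ be the standard parahoric
subgroup. Thus $P_\emptyset$ is the Iwahori subgroup and
$P_{\{1,\dots,\ell\}}=G(\C[[t]])$. Let $\X_J$ be defined like $\X$, but with
$P_J$ as the structure group on the formal disc at $x$. We recall two
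standard facts (cf.\ \cite{LS}, \cite{Heinloth}).

First, the $\X_J$ are smooth connected algebraic stacks. For $J\subset J'$
the morphism $\X_J\to\X_{J'}$ is an \'etale locally trivial fibration with
fibre $P_{J'}/P_J$. In particular $\X_\emptyset\to\X_{\{i\}}$ is a
$\Pp^1$-fibration. We call its fibres the \emph{lines of type $i$}.

Second, let $\Fl=G(\C((t)))/P_\emptyset$ be the affine flag variety.
Suppose we are given a bundle on $C\setminus\{x\}$, with its $Y$-structure
and with a trivialization over the punctured disc at $x$. Then gluing
defines a morphism $\Fl\to\X_\emptyset$. It identifies each
$\gamma P_J/P_\emptyset$ with a fibre of $\X_\emptyset\to\X_J$.

\begin{definition}
The \emph{weight} of a line bundle or $\Q$-divisor on $\X_\emptyset$ is
$\sum_id_i\Lambda_i$, where $d_i$ is its degree on the lines of type $i$.
\end{definition}

\begin{lemma}
\label{chains}
Any two points of $\X_\emptyset$ lying over the same stratum are joined by
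a chain of lines.
\end{lemma}
\begin{proof}
Every $G$-bundle on $C\setminus\{x\}$ is trivial (cf.\ \cite{DS}). Since
$G$ is simply connected and $\Oo_\Sigma$ is artinian, $H$ is generated by
root subgroups. Hence $G(\Oo(C\setminus\{x\}))\to H$ is surjective. So the
two points become isomorphic over $C\setminus\{x\}$, and they lie in the
image of one morphism $\Fl\to\X_\emptyset$. By the Bruhat decomposition,
any two points of $\Fl$ are joined by a chain of curves
$\gamma P_{\{i\}}/P_\emptyset$.
\end{proof}

The next lemma is a version of the product theorem of \cite{EV} and
\cite{Hwang1}.

\begin{lemma}
\label{product}
Let $S$ be a smooth variety and $\Gamma$ an effective $\Q$-divisor on
$\Pp^1\times S$, of degree less than one on the fibres of the projection
$\pi$ to $S$. Then the non-klt locus of $\Gamma$ is a union of fibres.
\end{lemma}
\begin{proof}
Put $\J=\J(\Gamma)$. The $\Q$-divisor class $\Oo(1)-\Gamma$ is $\pi$-ample,
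so the relative form of Nadel's vanishing theorem gives $R^1\pi_*\J(-1)=0$.
The resolution of the diagonal of $\Pp^1$ yields an exact sequence
$$
\pi^*\pi_*\J\longrightarrow\J\longrightarrow
\big(\pi^*R^1\pi_*\J(-1)\big)\otimes\Oo(-1).
$$
Thus $\J$ is generated by the ideal $\pi_*\J\subseteq\Oo_S$.
\end{proof}

\begin{proposition}
\label{saturation}
Let $\Gamma$ be an effective $\Q$-divisor on $\X_\emptyset$.
\begin{enumerate}
\item
If all coefficients of the weight of $\Gamma$ are less than one, then the
non-klt locus of $\Gamma$ is the preimage of a union of strata.
\item
If $Y$ is homogeneous and the weight of $\Gamma$ is at most $\rho$, then
$\Gamma$ is log canonical.
\end{enumerate}
\end{proposition}
\begin{proof}
1. Apply \ref{product} over smooth charts of $\X_{\{i\}}$. It shows that a
line which meets the non-klt locus is contained in it. Now use
\ref{chains}.

2. Let $0<\epsilon<1$. By part 1 the non-klt locus of $(1-\epsilon)\Gamma$
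is empty or everything. It lies in the support of $\Gamma$, so it is empty.
Let $\epsilon$ tend to zero.
\end{proof}

\section{Theta functions and their singularities}
\label{theta}

Fix distinct points $z_1,\dots,z_n\in C\setminus\{x\}$, where $n=0$ is
allowed. Let $\M$ be the stack of $G$-bundles with reductions to $B$ at the
$z_i$. It is $\X(Y)$ for $Y=(G/B)^n$.

Every line bundle $\Ll$ on $\M$ is the tensor product of $\Ll_0^k$, for a
unique integer $k$, with line bundles attached to characters of $B$ at the
points $z_i$. The pull-back of $\Ll$ to $\M_\emptyset$ has weight
$k\Lambda_0$. Moreover $\Ll_0^{2h}$ is the inverse of the determinant of
cohomology of the adjoint bundle. For all this see \cite{KNR}, \cite{LS}
and \cite{Sorger}.

\begin{definition}
The integer $k$ is the \emph{level} of $\Ll$. A \emph{theta divisor of level
$k$} is the divisor of a nonzero section of a line bundle of level $k$.
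\end{definition}

A nonempty theta divisor has level at least one. Otherwise all its
multiples would be log canonical by \ref{saturation}.2.

\begin{definition}
\label{nu}
Let $i_0=0,i_1,\dots,i_{p-1}$ be the longest sequence of distinct nodes with
the following property: for $a<p-1$, the node $i_{a+1}$ is the only
neighbour of $i_a$ other than $i_{a-1}$, and it is joined to $i_a$ by a
simple bond. Let $q$ be the largest of the numbers
$-\langle\alpha_{i_{p-1}},\alpha_l^\vee\rangle$, where $l$ runs through the
nodes outside the sequence. We set
$$
\nu(G):=p+\frac1q\qquad\text{and}\qquad
c(G):=2\sum_{i=1}^\ell\frac{(\omega_i,\omega_i)}{a_i^\vee}.
$$
\end{definition}

The pair $(p,q)$ is $(1,2)$ for $A_1$ and $C_\ell$, and $(1,1)$ for the
other $A_\ell$. It is $(2,3)$ for $G_2$, $(2,2)$ for $B_3$, and $(2,1)$ for
$B_\ell$ and $D_\ell$ with $\ell\geq4$. For $F_4,E_6,E_7,E_8$ it is
$(3,2),(3,1),(4,1),(6,1)$. This gives the table of the introduction.

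\begin{theorem}
\label{main}
Let $D=\Div\tau$ be a theta divisor of level $k\geq1$ on $\M$.
\begin{enumerate}
\item
The $\Q$-divisor $\frac1kD$ is log canonical. It is klt unless $D=kD'$ for
a theta divisor $D'$ of level one.
\item
If $k=1$, then
$$
\me(D)\ \geq\ \lct\big((\tau)+J_\tau^2\big)\ \geq\ \nu(G).
$$
\item
If $D$ has multiplicity $m$ along an integral closed substack
$Z\subset\M$, then
$$
\codim Z\ \geq\ h\,\frac mk-c(G).
$$
For $G=\SL_r$ one has, more precisely,
$$
\codim Z\ \geq\ \sum_{i\in\Z/r}\max\Big(0,\frac mk-|i|\Big),
$$
where $|i|$ is the distance from $i$ to $0$ in $\Z/r$.
\end{enumerate}
\end{theorem}

We prove this in section \ref{proof}, after the preparations of section
\ref{exterior}.

\begin{corollary}
\label{rational}
A theta divisor $D$ of level one is irreducible and normal and has rational
singularities. Its singular locus has codimension at least $2\nu(G)$ in
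$\M$. If $n=0$ and $g\geq2$, then the image of its semistable part in the
coarse moduli space of semistable $G$-bundles is normal with rational
singularities.
\end{corollary}
\begin{proof}
Each component has positive level, so $D$ is integral. Since $\nu(G)>1$,
(S1) shows that it has rational singularities, and in particular it is
normal. The ideal $(\tau)+J_\tau^2$ vanishes to order at least two along
the singular locus, which gives the codimension. The coarse moduli space is
a good quotient of a smooth chart of the semistable locus by a reductive
group. So the last assertion follows from Boutot's theorem that rational
singularities pass to such quotients (cf.\ \cite{Boutot}).
\end{proof}

\section{Exterior powers}
\label{exterior}

In this section $\tau$ is a nonzero section of a line bundle $\Ll$ of level
$k\geq1$ on $\M$. Pull-backs of $\Ll$ and of the ideals $\df_b$ are denoted
by the same symbols.

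Choose a further point $y\in C\setminus\{x,z_1,\dots,z_n\}$ with a local
parameter $u$. Let $\M^{(N)}\to\M$ be the stack of trivializations along the
subscheme $Ny$. It is again of the form $\X(Y)$ with homogeneous $Y$, so
\ref{saturation}.2 applies to $\M^{(N)}_\emptyset$.

Let $\M^{(\infty)}$ be the limit of the $\M^{(N)}$. Each $\xi\in\g((u))$
defines a vector field on it, by changing the gluing at $y$. This action
lifts to an action of the affine Kac--Moody algebra $\widehat\g$ on $\Ll$ by
differential operators of order at most one. The lift extends the natural
action of $\g[[u]]$ (cf.\ \cite{BL}, \cite{LS}, \cite[Chapter 18]{FB}).

Let $W_b\subset H^0(\M^{(\infty)},\Ll)$ be the span of the sections
$\xi_1\cdots\xi_a\tau$ with $\xi_i\in\widehat\g$ and $0\leq a\leq b$. Every
element of $W_b$ is a section of $\df_b\Ll$. It is annihilated by
$u^N\g[[u]]$ for large $N$, because $\tau$ is annihilated by $\g[[u]]$.
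Hence it descends to some $\M^{(N)}$.

Now let $J$ be a proper subset of $I$ containing $0$. Let
$\lf\subset\g((t))$ be the derived Lie algebra of the standard Levi subgroup
of $P_J$. Let $U_b$ be the part of order at most $b$ of its enveloping
algebra. A fibre $F\cong P_J/P_\emptyset$ of
$\M^{(\infty)}_\emptyset\to\M^{(\infty)}_J$ is the flag variety of $\lf$. By
the Borel--Weil theorem,
$$
V:=H^0(F,\Ll)
$$
is an irreducible $\lf$-module, and $V^\vee$ has highest weight $k\Lambda_0$.

The following lemma trades derivatives at $x$ for derivatives at $y$.

\begin{lemma}
\label{ward}
The image of the restriction map $W_b\to V$ contains $U_b\cdot(\tau|_F)$.
\end{lemma}
\begin{proof}
The points of $F$ are obtained as follows. There is a fixed bundle
$E^\circ$ on $C\setminus\{x\}$, with reductions at the $z_i$, a formal
trivialization at $y$, and a trivialization over the punctured disc at $x$.
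It is glued to the trivial bundle on the disc by an element
$\gamma\in P_J$. The vector field of $a\in\lf$ on $F$ replaces $\gamma$ by
$(1+\epsilon a)\gamma$.

Since $P_J$ is bounded, there is an $M$ with
$\operatorname{Ad}(\gamma)^{-1}(t^M\g[[t]])\subset\g[[t]]$ for all
$\gamma\in P_J$. Since $C\setminus\{y\}$ is affine, there is a section
$\eta$ of $\ad E^\circ$ over $C\setminus\{x,y\}$ which vanishes at the $z_i$
and whose expansion $\eta_x$ is congruent to $a$ modulo $t^M\g[[t]]$.

By the choice of $M$, the elements $a$ and $\eta_x$ induce the same tangent
vector to $\M^{(\infty)}$ at each point of $F$. The automorphism
$1+\epsilon\eta$ shows that changing the gluing by $\eta$ at $x$ and $y$
simultaneously gives the trivial deformation. So there is a single element
of $\g((u))$, namely $\pm\eta_y$, whose vector field agrees with that of $a$
at all points of $F$.

Lift this element to $\xi\in\widehat\g$. The operators $s\mapsto(\xi s)|_F$
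and $s\mapsto a\cdot(s|_F)$ on local sections of $\Ll$ have the same symbol.
They therefore differ by a regular function on $F$, that is, by a constant
$\kappa$. Thus $a\cdot(s|_F)=(\xi s+\kappa s)|_F$ for all $s$. The lemma
follows by induction on $b$.
\end{proof}

\begin{definition}
Let $\varpi_J=\sum_{j\in J}c_j\alpha_j$ be determined by the conditions
$\langle\varpi_J,\alpha_j^\vee\rangle=\delta_{0j}$ for $j\in J$. We put
$$
\mu_J:=\Lambda_0-\varpi_J,\qquad e_J:=c_0,\qquad d=d_J:=\dim V.
$$
Let $v\in V$ be a highest weight vector. We define integers
$0=a_1\leq\dots\leq a_d$ by the requirement that exactly $\dim U_bv$ of them
are at most $b$, for every $b$.
\end{definition}

Observe that the coefficient of $\Lambda_j$ in $\mu_J$ is zero for $j\in J$.
A Chevalley involution identifies $V$ with $V^\vee$ and preserves $U_b$, so
the $a_i$ may equally be computed in $V^\vee$.

\begin{proposition}
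\label{determinant}
For large $N$ there is a nonzero section $\Delta_J$ of a line bundle on
$\M^{(N)}_\emptyset$ with the following properties.
\begin{enumerate}
\item
The line bundle has weight $dk\mu_J$.
\item
The local equations of $\Delta_J$ lie in the ideal
$$
\sum_{w\in S_d}\ \prod_{i=1}^d\df_{a_i+a_{w(i)}}.
$$
\item
If $\tau$ vanishes to order $m$ along a subvariety of a smooth chart of
$\M^{(N)}_\emptyset$, then $\Delta_J$ vanishes along it to order at least
$d(m-2ke_J)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose the fibre $F$ such that $\tau|_F\neq0$. The lines $[\varphi]$ in $V$
with $\dim U_b\varphi<\dim U_bv$ form a closed invariant subset of the
projective space of $V$. This subset does not meet the unique closed orbit,
so it is empty. By \ref{ward} we can therefore choose sections
$s_i\in W_{a_i}$ $(1\leq i\leq d)$ whose restrictions to $F$ form a basis
of $V$.

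Take $N$ so large that the $s_i$ descend to $\M^{(N)}$, and let
$\pi:\M^{(N)}_\emptyset\to\M^{(N)}_J$ be the projection. The $s_i$ define
sections of the vector bundle $\V:=\pi_*\Ll$ of rank $d$. We set
$$
\Delta_J:=\pi^*(s_1\wedge\dots\wedge s_d)\in
H^0\big(\M^{(N)}_\emptyset,\pi^*{\textstyle\bigwedge^d}\V\big).
$$
This section does not vanish on the image of $F$.

1. The weight can be computed after pull-back to $\Fl$. There $\Ll$ is
homogeneous under the Kac--Moody group, and $\pi^*\V$ is the homogeneous
bundle with fibre $V$ (cf.\ \cite{Kumar}). So $\pi^*\V$ is filtered by line
bundles whose weights are the weights $k\Lambda_0-\sum_{j\in J}n_j\alpha_j$
of $V^\vee$. Their sum vanishes on $\alpha_j^\vee$ for all $j\in J$. It must
therefore be $dk(\Lambda_0-\varpi_J)$. We note for later use that the
numbers $n_0$ add up to $dke_J$.

2. Let $\V^{a}\subset\pi^*\V$ be the kernel of the map to the relative jets
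of order $a$ of $\Ll$. At a point of a fibre, it consists of the sections on
that fibre which vanish to order greater than $a$ at the point. Evaluation
at the base point of $F$ is a highest weight vector of $V^\vee$, and its
translates under $U_a$ span the derivatives of order at most $a$ at that
point. By homogeneity $\V^a$ is a subbundle, and its corank is the number of
indices $i$ with $a_i\leq a$.

Locally we can thus choose a frame $f_1,\dots,f_d$ of $(\pi^*\V)^\vee$ in
which $f_i$ is given by a relative differential operator of order at most
$a_i$. Since $s_j$ is a section of $\df_{a_j}\Ll$, we have
$f_i(s_j)\in\df_{a_i+a_j}$. A local equation of $\Delta_J$ is
$\det(f_i(s_j))$, and the claim follows by expanding the determinant.

3. The ideal $\df_b$ vanishes to order at least $m-b$ along the subvariety.
By part 2, $\Delta_J$ vanishes to order at least $dm-2\sum_ia_i$. It remains
to show that $\sum_ia_i\leq dke_J$.

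The highest weight line of $V^\vee$ is stable under the maximal parabolic
subalgebra belonging to the node $0$. So $V^\vee$ is generated from this
line by root vectors for the negative roots which involve $\alpha_0$. Hence
the weight space of $k\Lambda_0-\sum n_j\alpha_j$ is reached from the
highest weight line by $U_{n_0}$. This implies that $\sum_ia_i$ is at most
the sum of the numbers $n_0$, which is $dke_J$.
\end{proof}

For $J=\emptyset$ we put $\Delta_\emptyset:=\tau$, $d_\emptyset:=1$,
$\mu_\emptyset:=\Lambda_0$ and $e_\emptyset:=0$. Parts 1 and 3 of the
proposition hold in this case too.

\section{Proof of theorem \ref{main}}
\label{proof}

Choose $N$ so large that all the $\Delta_J$ are defined on
$\M^{(N)}_\emptyset$. The morphism $\M^{(N)}_\emptyset\to\M$ is smooth and
surjective, so we may work on smooth charts of $\M^{(N)}_\emptyset$.
Propositions \ref{saturation}.2 and \ref{determinant}.1 give the following
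statement, on which all three parts rest.

\begin{proposition}
\label{key}
Let $\gamma_J\geq0$ be rational numbers with $\sum_J\gamma_J\mu_J\leq\rho$.
Then the $\Q$-divisor
$$
\sum_J\frac{\gamma_J}{d_Jk}\Div\Delta_J
$$
is log canonical. \qed
\end{proposition}

\begin{proof}[Proof of theorem \ref{main}]
1. Taking only $J=\emptyset$ in \ref{key}, we see that $\frac1kD$ is log
canonical. Suppose that it is not klt. Then there is a divisorial valuation
$v$ with $A(v)=v(\tau)/k$. Let $m$ be the multiplicity of $\tau$ along the
centre of $v$.

Consider $J=\{0\}$. Here $e_J=\frac12$, and $\mu_J$ does not involve
$\Lambda_0$. By \ref{key} the divisor $\frac1kD+\epsilon\Div\Delta_J$ is log
canonical for small $\epsilon>0$. Hence $v(\Delta_J)=0$, and
\ref{determinant}.3 shows that $m\leq k$.

By (S3), applied at a general point of the centre, $D$ has a component $D'$
of multiplicity $k$. Since nonempty theta divisors have positive level, $D'$
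has level one and $D=kD'$.

2. Let $k=1$ and $\af:=\df_0+\df_1^2$. Let $i_0,\dots,i_{p-1}$ and $q$ be as
in \ref{nu}. For $1\leq j\leq p$ put $J_j:=\{i_0,\dots,i_{j-1}\}$ and
$\Delta_j:=\Delta_{J_j}$. The diagram $J_j$ is of type $A_j$, with the node
$0$ at one end. Therefore $d=j+1$ and $(a_1,\dots,a_d)=(0,1,\dots,1)$.

Consider a product in \ref{determinant}.2. If $w(1)=1$, it contains the
factor $\df_0$. Otherwise it contains two factors $\df_1$. Hence
$\Delta_j\in\af$.

The weight of $\Delta_j$ is
$$
(j+1)\Lambda_0-j\alpha_{i_0}-(j-1)\alpha_{i_1}-\dots-\alpha_{i_{j-1}}
=\sum_{l\notin J_j}-\langle\alpha_{i_{j-1}},\alpha_l^\vee\rangle\Lambda_l,
$$
because $i_{j-1}$ is the only node of $J_j$ with neighbours outside $J_j$.
For $j<p$ this weight is $\Lambda_{i_j}$. For $j=p$ it involves only nodes
outside $J_p$, with coefficients at most $q$. Consequently
$$
\Div\tau+\Div\Delta_1+\dots+\Div\Delta_{p-1}+\tfrac1q\Div\Delta_p
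$$
has weight at most $\rho$ and is log canonical. All the sections occurring
here lie in $\af$. So for every divisorial valuation $v$ we get
$$
A(v)\ \geq\ \Big(p+\frac1q\Big)v(\af).
$$
Thus $\lct(\af)\geq\nu(G)$. The other inequality is (S1).

3. Let $v$ be the order of vanishing along a component of the preimage of
$Z$ in a chart. Then $A(v)=\codim Z$. From \ref{key} and
\ref{determinant}.3 we obtain
$$
\codim Z\ \geq\ \sum_J\gamma_J\max\Big(0,\frac mk-2e_J\Big)
\qquad\text{whenever}\quad\sum_J\gamma_J\mu_J\leq\rho.
\eqno(*)
$$

For $1\leq i\leq\ell$ let $J=I\setminus\{i\}$. Then $\mu_J$ is a multiple of
$\Lambda_i$, and the relation between the $a_i^\vee$ and the roots shows
that $\mu_J=\Lambda_i/a_i^\vee$. As a weight of $\g$ we thus have
$\varpi_J=-\omega_i/a_i^\vee$. Since $\alpha_0$ is long,
$$
e_J=(\varpi_J,\varpi_J)=(\omega_i,\omega_i)/(a_i^\vee)^2.
$$
Take $\gamma_J=a_i^\vee$ for these sets and $\gamma_\emptyset=1$. Then
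$\sum\gamma_J\mu_J=\rho$, and $(*)$ gives $\codim Z\geq hm/k-c(G)$.

For $G=\SL_r$ identify $I$ with $\Z/r$. For $1\leq a\leq r/2$ let
$J=\{i\mid |i|<a\}$. Then
$$
\varpi_J=\sum_{|i|<a}\frac{a-|i|}2\,\alpha_i,\qquad
e_J=\frac a2,\qquad \mu_J=\frac{\Lambda_a+\Lambda_{-a}}2.
$$
Take $\gamma_J=2$ if $2a<r$, $\gamma_J=1$ if $2a=r$, and
$\gamma_\emptyset=1$. Again $\sum\gamma_J\mu_J=\rho$, and $(*)$ is the
asserted inequality.
\end{proof}

\section{Extremal divisors}
\label{sharp}

In this section $n=0$. We first show that no constant $\nu(G)$ can be
improved. For $C=\Pp^1$ the space $H^0(\Bun_G,\Ll_0)$ has dimension one
(cf.\ \cite{KNR}), so there is exactly one theta divisor of level one.

\begin{proposition}
\label{genus zero}
For $C=\Pp^1$ and every $G$, the theta divisor of level one has minimal
exponent $\nu(G)$.
\end{proposition}
\begin{proof}
Let $\lambda$ be a dominant cocharacter of $G$ with $(\lambda,\lambda)>2$,
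and let $E$ be the bundle obtained from $\Oo(1)$ by means of $\lambda$. The
group $\mathbb{G}_m$ acts on $E$ through $\lambda$. It therefore acts on a
formal versal deformation, whose base is the completion of
$$
H^1(\Pp^1,\ad E)=\bigoplus_{\alpha>0}H^1(\Pp^1,\Oo(-\alpha(\lambda))).
$$
With a suitable choice of sign, each positive root $\alpha$ with
$\alpha(\lambda)\geq2$ contributes $\alpha(\lambda)-1$ coordinates of weight
$\alpha(\lambda)$.

The determinant of cohomology of $\ad E$ has weight
$$
\pm\sum_\alpha\alpha(\lambda)(\alpha(\lambda)+1)=\pm2h(\lambda,\lambda),
$$
where the sum runs over all roots. So the fibre of $\Ll_0$ has weight
$\pm(\lambda,\lambda)$. It follows that the theta function is given by a
nonzero weighted homogeneous polynomial of degree $(\lambda,\lambda)$. This
polynomial has no linear term, since
$\alpha(\lambda)\leq\sqrt{2(\lambda,\lambda)}<(\lambda,\lambda)$.

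Put $\sigma(\lambda):=\sum_{\alpha>0}\alpha(\lambda)$. The weights of the
coordinates add up to $h(\lambda,\lambda)-\sigma(\lambda)$. The minimal
exponent at a point depends only on the formal germ (cf.\
\cite[Section 3]{CKM}), so (S2) gives
$$
\me\ \leq\ h-\sigma(\lambda)/(\lambda,\lambda).
$$
For the following $\lambda$, in Bourbaki's coordinates and numbering, the
right hand side equals $\nu(G)$.
$$
\begin{array}{l|l|c|c|c}
G&\lambda&(\lambda,\lambda)&\sigma(\lambda)&h\\ \hline
A_1&(2,-2)&8&4&2\\
A_2&(2,-1,-1)&6&6&3\\
A_\ell,\ \ell\geq3&(1,1,0,\dots,0,-1,-1)&4&4\ell-4&\ell+1\\
B_3&(2,0,0)&4&10&5\\
B_\ell,\ \ell\geq4&(1,1,1,1,0,\dots,0)&4&8\ell-16&2\ell-1\\
C_\ell,\ \ell\geq2&(1,1,0,\dots,0)&4&4\ell-2&\ell+1\\
D_\ell,\ \ell\geq4&(1,1,1,1,0,\dots,0)&4&8\ell-20&2\ell-2\\
G_2&\text{highest coroot}&6&10&4\\
F_4&\text{highest coroot}&4&22&9\\
E_6&\omega_1+\omega_6&4&32&12\\
E_7&\omega_6&4&52&18\\
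E_8&\omega_1&4&92&30
\end{array}
$$
The opposite inequality is \ref{main}.2.
\end{proof}

In type $A$ the bounds are attained on every curve. I do not know whether
this is so for the exceptional groups.

\begin{proposition}
\label{determinantal}
Let $C$ be arbitrary, $G=\SL_r$ and $\deg\xi=g-1$.
\begin{enumerate}
\item
For $1\leq m\leq(r+1)/2$, the locus of bundles with
$h^0(E\otimes\xi)\geq m$ is nonempty and of pure codimension $m^2$.
\item
For $r\geq3$ one has $\me(\Theta_\xi)=2$.
\item
For $r\geq3$, the divisor $\{h^0\neq0\}$ in the stack of all vector bundles
of rank $r$ and degree $r(g-1)$ has minimal exponent $2$.
\end{enumerate}
\end{proposition}
\begin{proof}
1. A general sum of line bundles of degree zero with trivial determinant
does not lie in $\Theta_\xi$. So $\Theta_\xi$ is a theta divisor of level
one. Locally it is the determinant of a square matrix with kernel
$H^0(E\otimes\xi)$. Hence each component of our locus has codimension at
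most $m^2$, and $\Theta_\xi$ has multiplicity at least $m$ along it. By
\ref{main}.3 the codimension is at least $\sum_{|i|<m}(m-|i|)=m^2$. The
locus contains every bundle with a line subbundle of large degree.

2. By part 1 the divisor is singular along a locus of codimension four. At
a general point of this locus, give weight $1$ to four normal coordinates
and weight $\epsilon$ to the others. As $\epsilon$ tends to zero, (S2)
gives $\me\leq2$. The opposite inequality is \ref{main}.2.

3. The upper bound follows as in part 2. For the lower bound, pull back
along the smooth surjective morphism $(E,\xi)\mapsto E\otimes\xi$. The
restriction of the ideal $\df_0+\df_1^2$ to a slice with fixed $\xi$
contains the corresponding ideal of $\Theta_\xi$. The log canonical
threshold does not increase under restriction (cf.\ \cite[9.5.1]{Laz}), so
it is at least $2$. Now apply (S1).
\end{proof}

For a general curve and stable bundles, the value $2$ was found in
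\cite{Budur}. The analogue of part 3 fails in rank one, where hyperelliptic
Jacobians have minimal exponent $3/2$ (cf.\ \cite{SY}).

The factor $h$ in \ref{main}.3 cannot be increased in general. For
$G=\SL_2$ and large $a$, the bundles with a line subbundle of degree $a$
form a locus of codimension $2a+g-1$, along which $\Theta_\xi$ has
multiplicity at least $a$.

\section{Nodal curves and the compactification $\KGl_r$}
\label{nodal}

Let $C$ be the normalization of an irreducible curve $C_0$ with one node,
and let $\Sigma=\{p_1,p_2\}$ be the preimage of the node. Then
$H=G\times G$. For $Y=G$ the stack $\X(Y)$ is the stack of $G$-bundles on
$C_0$. We define the level of a divisor on any $\X(Y)$ as its degree on the
lines of type $0$. Since $G$ is homogeneous under $H$, proposition
\ref{saturation}.2 shows that the first assertion of \ref{main}.1 also holds
for $C_0$.

Now let $G=\SL_r$ and $Y=\KGl_r$. By \cite[4.2, 5.5, 5.6]{Kausz1}, this is a
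smooth projective $H$-variety. Its boundary is an invariant divisor with
normal crossings, and it parametrizes generalized isomorphisms. Thus
$\K:=\X(\KGl_r)$ is the stack of bundles $E$ on $C$ with trivialized
determinant, together with a generalized isomorphism from $E[p_1]$ to
$E[p_2]$. The same construction without the condition on the determinant
gives the normalization of the special fibre of the Gieseker type
degeneration (cf.\ \cite{Kausz2}). Let $\partial\subset\K$ be the divisor
defined by the boundary of $\KGl_r$.

\begin{proposition}
Let $D$ be an effective divisor of level $k\geq1$ on $\K$. Then the pair
$(\K,\partial+\frac1kD)$ is log canonical outside the union of the strata
contained in $D$.
\end{proposition}
\begin{proof}
The line bundle $\Oo(\partial)$ is pulled back from $[Y/H]$, so it has
weight zero. For $0<\epsilon<1$ the divisor
$\Gamma=(1-\epsilon)(\partial+\frac1kD)$ therefore has weight
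$(1-\epsilon)\Lambda_0$. By \ref{saturation}.1 its non-klt locus is a union
of strata. Since $\partial$ has normal crossings, this locus lies in $D$.
Hence $\Gamma$ is klt outside the strata contained in $D$. Let $\epsilon$
tend to zero.
\end{proof}

\end{document}
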